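\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\def\re{{\mathbb R}}
\def\C{{\mathbb C}}
\def\X{{\mathbf X}}
\def\cN{{\mathcal N}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\Sp{{\mathbb S}}
\def\ga{\gamma}
\def\ka{\kappa}
\def\Re{\operatorname{Re}}

\begin{document}

\title[]{On the cohomological equation and the ergodicity of frame flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cohomological equation $\X u=f$ for sections of a Hermitian vector bundle over a closed negatively curved manifold. When $f$ is polynomial in the velocities we give a sharp bound for the degree of $u$. We use it to prove a conjecture of M. Brin in all dimensions $n\geq 3$: the frame flow of a closed oriented manifold with strictly $1/4$-pinched negative curvature is ergodic. Pointwise pinching suffices.
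\end{abstract}

\maketitle

\section{Introduction}

This paper is about polynomial solutions of the cohomological equation of a geodesic flow. Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\geq 3$, with unit sphere bundle $\pi:SM\to M$. Points of $SM$ are written $(x,y)$.

Let $E\to M$ be a Hermitian vector bundle with a unitary connection of curvature $R^E$. Covariant differentiation along the geodesic flow defines an operator $\X$ on sections of $\pi^*E$, and the {\it cohomological equation} is
\[\X u=f.\]
A section has {\it degree} at most $k$ if its restriction to every sphere $S_xM$ is given by a polynomial in $y$ of degree at most $k$.

In \cite{DP}, N.S. Dairbekov and G.P. Paternain ask, for functions and for general magnetic flows, what can be said about $u$ when $f$ has finite degree. They treat the case of degree one by means of an integral Pestov identity. For bundles over a negatively curved manifold, C. Guillarmou, G.P. Paternain, M. Salo and G. Uhlmann \cite{GPSU} showed, also with a Pestov identity, that $u$ has finite degree. The curvature of $E$ may however push the degree of $u$ above that of $f$, and the applications depend on knowing how far. Our first result gives the optimal bound.

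\bigskip

\noindent{\bf Theorem A.} {\it Suppose the sectional curvature $K$ of $M$ is negative. If $u\in C^\infty(SM,\pi^*E)$ and $\X u$ has degree at most $\ell$, then
\[\deg u\leq\max\left\{\ell-1,\ \max_{v,w}\frac{\|R^E(v,w)\|}{|K(v,w)|}\right\},\]
where $(v,w)$ ranges over orthonormal pairs and $\|\cdot\|$ is the operator norm.}

\bigskip

Equality holds for $u=y^{\otimes k}$ on a hyperbolic manifold, where $\X u=0$.

Our main application concerns the {\it frame flow}. Let $M$ be oriented and let $FM$ be its bundle of positive orthonormal frames. The frame flow moves a frame by parallel transport along the geodesic tangent to its first vector. It preserves the measure which is locally the product of the Liouville measure and the Haar measure of $SO(n-1)$.

We say that $M$ is {\it strictly $\delta$-pinched} if $K<0$ and, at every $x\in M$, the minimum of $|K|$ over the planes of $T_xM$ is larger than $\delta$ times the maximum. This pointwise condition holds in particular if $-1\leq K<-\delta$.

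\bigskip

\noindent{\bf Theorem B.} {\it Let $M$ be a closed oriented strictly $1/4$-pinched manifold of dimension $n\geq3$. Then the frame flow of $M$ is ergodic.}

\bigskip

For $-1\leq K<-1/4$ this was conjectured by M. Brin \cite{Br2}. The constant cannot be lowered. Compact quotients of complex hyperbolic space, which provide the critical examples of \cite{DP}, have $-1\leq K\leq-1/4$, and their frame flows preserve the unitary frames.

The problem has a long history. Brin and M. Gromov \cite{BG} proved ergodicity for odd $n\neq7$ assuming only $K<0$. In the other dimensions, Brin and H. Karcher \cite{BK} and K. Burns and M. Pollicott \cite{BP} proved it for pinching close to $1$. The best constants known to us are due to M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann \cite{CLMS}. They are about $0.28$ for $n\equiv2\pmod 4$, $n\neq134$, about $0.56$ for large multiples of $4$, and about $0.50$ for $n=7$. See also \cite{CLMS2}, and \cite{Bea} for magnetic frame flows.

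We follow the strategy introduced in \cite{CLMS}: a non-ergodic frame flow yields a tensor valued solution of $\X u=0$, and one bounds its degree by studying the leading term. There are three new ingredients.

First, we evaluate the leading term on complex null vectors and apply the maximum principle in place of an integral identity. This is modelled on vanishing theorems involving holomorphic sectional curvature (cf. \cite{Ya}). It gives Theorem A, and it shows that an even invariant field of projections is quadratic in $y$. Second, we rule out quadratic projections by a maximum principle along a single geodesic. Third, we exclude the $U(3)$ and $G_2$-structures which may occur for $n=7,8$. Their leading terms turn out to be squares of spinors, to which we apply a curvature inequality that is sharp for $n=8$. The remaining special case of \cite{CLMS}, $n=134$, is removed in the appendix by elementary topology.

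\subsection{Below one quarter} Brin also conjectured \cite{Br2} that, without any pinching, ergodicity can only fail because of a reduction of the Riemannian holonomy. In certain dimensions our method proves this in a range which includes all metrics $C^2$-close to complex hyperbolic ones.

\bigskip

\noindent{\bf Theorem C.} {\it Let $M$ be closed, oriented and strictly $2/11$-pinched, with $n=4$ or $n\equiv2\pmod 4$, $n\geq6$. Then the frame flow is ergodic if and only if no finite Riemannian cover of $M$ is K\"ahler.}

\bigskip

\section{Preliminaries}

\subsection{Curvature} We use the convention $K(v,w)=\langle R(v,w)w,v\rangle$ for orthonormal $v,w$, and we write
\[\ka:=-K,\qquad R(a,b,c,d):=\langle R(a,b)c,d\rangle.\]
We identify $\Lambda^2T_xM$ with $\mathfrak{so}(T_xM)$ by $(a\wedge b)c=\langle a,c\rangle b-\langle b,c\rangle a$. The symmetric operator $\cR(v\wedge w):=R(v,w)$ then satisfies $\langle\cR(v\wedge w),v\wedge w\rangle=\ka(v,w)$.

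Suppose $M$ is strictly $\delta$-pinched. When working at one point we multiply $R$ by a positive constant so that
\begin{equation}\label{norm}
1<\ka<1/\delta.
\end{equation}
Berger's inequality \cite{Be} then says that for orthonormal $a,b,c,d$,
\begin{equation}\label{berger}
|R(a,b,c,d)|<B_\delta:=\tfrac23\left(\tfrac1\delta-1\right).
\end{equation}
Note that $B_{1/4}=2$ and $B_{2/11}=3$.

\subsection{Leading terms} Hermitian products are linear in the first argument, and real bundles are complexified when needed. A vector $z\in T_xM\otimes\C$ is {\it null} if $g(z,z)=0$, where $g$ is extended bilinearly. Every non-zero null vector is a positive multiple of $v+iw$ with $v,w$ orthonormal.

Consider a polynomial of degree at most $k$. Its restriction to the unit sphere has degree at most $k-1$ if and only if its homogeneous part of degree $k$ is divisible by $|y|^2$, that is, vanishes on null vectors.

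If $u$ has degree exactly $k$, its {\it leading term} $U$ is its component in spherical harmonics of degree $k$. We regard $U$ as a smooth field over $M$ of homogeneous harmonic polynomials with values in $E$. Since $(\X U)(y)=(\nabla_yU)(y)$, the condition $\deg\X u\leq k$ implies
\begin{equation}\label{ck}
(\nabla_zU)(z)=0\quad\mbox{for all null }z.
\end{equation}
Harmonic solutions of (\ref{ck}) are the twisted conformal Killing tensors of \cite{GPSU}. We need the following result from that paper.

\begin{Theorem}[\cite{GPSU}]\label{finite}
If $K<0$, $u\in C^\infty(SM,\pi^*E)$ and $\X u$ has finite degree, then $u$ has finite degree.
\end{Theorem}

\subsection{The transitivity group} Let $\cN\to SM$ be the bundle with fibre $y^\perp$. It is associated with the principal $SO(n-1)$-bundle $FM\to SM$. We call a section {\it invariant} if it is annihilated by $\X$. The next theorem is due to Brin \cite{Br1,Br2}; see \cite{Lef,CLMS} for this formulation.

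\begin{Theorem}\label{brin}
Let $M$ be oriented with $K<0$. There are a closed subgroup $H\subset SO(n-1)$ and a smooth flow invariant principal $H$-subbundle $Q$ of $FM\to SM$ on which the flow has a dense orbit. The frame flow is ergodic if and only if $H=SO(n-1)$.
\end{Theorem}

Thus smooth invariant sections of $\cN^{\otimes p}$ correspond exactly to $H$-fixed tensors on $\re^{n-1}$. Let $H_0$ be the identity component of $H$. Since $n\geq3$, the finite cover $Q/H_0\to SM$ is the unit sphere bundle of a finite cover of $M$. After passing to this cover, $H$ is replaced by $H_0$.

Restricting $Q$ to a fibre $S_xM$ reduces the structure group of $TS^{n-1}$ to $H$. The following classification is obtained in \cite[Section 3]{CLMS} from the work of P. Leonard \cite{Leo} and of M. \v Cadek and M. Crabb \cite{CC}.

\begin{Theorem}\label{top}
Suppose the structure group of $TS^{n-1}$ reduces to a closed connected proper subgroup $H\subset SO(n-1)$ which acts irreducibly on $\re^{n-1}$. Then, up to conjugacy in $O(n-1)$, one of the following holds:
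\begin{enumerate}
\item $n=7$ and $H\subset U(3)$;
\item $n=8$ and $H\subset G_2$;
\item $n=134$ and $H$ lies in the adjoint group of $E_7$.
\end{enumerate}
\end{Theorem}

By Lemma \ref{e7} in the appendix, the third case does not occur.

\section{Proof of Theorem A}

Let $V_2M$ be the compact manifold of triples $(x,v,w)$ with $v,w\in T_xM$ orthonormal, and put $z=v+iw$. Let $X_1$ and $X_2$ generate the parallel transport of $(v,w)$ along the geodesics tangent to $v$ and to $w$ respectively. Both fields preserve the natural measure on $V_2M$. They act on sections of the pull back of $E$ by covariant differentiation. Set
\[\cL:=X_1^2+X_2^2.\]

Let $U$ be a smooth field of homogeneous polynomials of degree $k$ with values in $E$, not necessarily harmonic. Put $\hat U(x,v,w):=U_x(z)$, and suppose (\ref{ck}) holds. Differentiating (\ref{ck}) in the direction $\bar z$ gives $(\nabla^2_{\bar z,z}U)(z)=0$. Since
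\[\nabla^2_{\bar z,z}=\nabla^2_{v,v}+\nabla^2_{w,w}+i(\nabla^2_{v,w}-\nabla^2_{w,v}),\]
the Ricci identity yields
\begin{equation}\label{bochner}
\cL\hat U=-i\big\{R^E(v,w)U(z)-dU_z(R(v,w)z)\big\}.
\end{equation}

\begin{Lemma}\label{max}
Suppose $U$ satisfies {\rm(\ref{ck})} and $\hat U\not\equiv0$. At a maximum point of $|\hat U|$ on $V_2M$ we have
\[k\,\ka(v,w)\,|\hat U|^2\leq\langle iR^E(v,w)\hat U,\hat U\rangle.\]
\end{Lemma}

\begin{proof} Let $W:=\{v,w\}^\perp\otimes\C$. Then
\begin{equation}\label{rz}
R(v,w)z=-i\ka z+\zeta,\qquad\zeta\in W.
\end{equation}
Both $\dot z=\zeta$ and $\dot z=i\zeta$ are tangent to the fibre of $V_2M$. Since $U$ is holomorphic in $z$, we get $\langle dU_z(\zeta),\hat U\rangle=0$ at a maximum point. Also $dU_z(z)=k\hat U$. Hence (\ref{bochner}) gives, at that point,
\[0\geq\tfrac12\cL|\hat U|^2\geq\Re\langle\cL\hat U,\hat U\rangle
=k\ka|\hat U|^2-\langle iR^E(v,w)\hat U,\hat U\rangle.\qedhere\]
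\end{proof}

For trivial $E$ the lemma recovers the absence of conformal Killing tensors in negative curvature \cite{DS}.

\subsection{Proof of Theorem A} By Theorem \ref{finite}, $u$ has finite degree $k$. If $k\geq\ell$, its leading term satisfies (\ref{ck}). Lemma \ref{max} then provides an orthonormal pair with $k|K(v,w)|\leq\|R^E(v,w)\|$.\qed

\begin{Remark}{\rm The generator of a magnetic flow on $(M,g)$ differs from $\X$ by a term which does not raise the degree. Hence the bound in Theorem A also holds for the solutions of finite degree of the magnetic cohomological equation, whatever the strength of the field.}
\end{Remark}

\section{Invariant tensors and spinors}

\subsection{The degree of an invariant tensor} For tensors orthogonal to $y$, the operator norm in Theorem A can be replaced by Berger's constant.

\begin{Proposition}\label{degree}
Let $M$ be strictly $\delta$-pinched with $\delta\leq1/4$, and let $p\geq1$. A non-zero smooth invariant section of $\cN^{\otimes p}\subset\pi^*TM^{\otimes p}$ has degree $k<pB_\delta$.
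\end{Proposition}

\begin{proof} The degree is finite by Theorem \ref{finite}. Let $U$ be the leading term. The contraction of $U(z)$ with a null vector $z$ vanishes in every slot, so $U(z)\in(\C z\oplus W)^{\otimes p}$.

Choose a maximal set of slots such that applying $z\wedge\cdot$ in each of them gives a polynomial $U'$ with $\hat U'\not\equiv0$. Let $j\geq0$ be the number of these slots. Then $U'$ has degree $k+j$ and satisfies (\ref{ck}). By maximality, after reordering the slots,
\[U'(z)\in(z\wedge W)^{\otimes j}\otimes(\C z)^{\otimes(p-j)}.\]
By (\ref{rz}), the compression of $iR(v,w)$ to $\C z$ is multiplication by $\ka$. Its compression to $z\wedge W\cong W$ is $\ka$ plus its compression to $W$.

Work at a maximum point of $|\hat U'|$ with the normalization (\ref{norm}). By (\ref{berger}) the compression to $W$ has norm $b<B_\delta$. Lemma \ref{max} gives $(k+j)\ka\leq p\ka+jb$. Since $\ka>1$ and $B_\delta>1$, we conclude that $k\leq p-j+jb<pB_\delta$.
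\end{proof}

\subsection{Invariant projections} A section is {\it even} if it is unchanged under $y\mapsto-y$.

\begin{Proposition}\label{proj}
Let $M$ be strictly $1/4$-pinched. There is no smooth even invariant field of orthogonal projections $P$ of $\cN$ with rank $r$, $0<r<n-1$.
\end{Proposition}

\begin{proof} Passing to the complementary projection if necessary, we may assume $2r<n$. Extend $P$ by zero on $\re y$. By Proposition \ref{degree} its degree is less than $4$. Being even, $P$ is therefore the restriction of a quadratic form $P(y)=P(y,y)$ with values in the symmetric endomorphisms of $T_xM$. For all $y\in TM$,
\begin{equation}\label{alg}
P(y)^2=|y|^2P(y),\qquad P(y)y=0,\qquad(\nabla_yP)(y)=0.
\end{equation}
For orthonormal $v,a$, the operator $2P(v,a)$ is the difference of the two projections $P((v\pm a)/\sqrt2)$. Hence
\begin{equation}\label{one}
\|2P(v,a)\|\leq1.
\end{equation}

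We first find vectors for which equality holds. Polarizing $P(y)y=0$ gives
\begin{equation}\label{pol}
P(y)y'+2P(y,y')y=0.
\end{equation}
Thus $\langle P(y)y',y'\rangle=-2\langle P(y,y')y,y'\rangle$ is symmetric in $y$ and $y'$. It follows that, for unit vectors, each of the relations $y'\in\operatorname{im}P(y)$ and $y'\in\ker P(y)$ is symmetric.

Fix unit vectors $v$ and $e\in\operatorname{im}P(v)$. Since $2r<n$, there is a unit vector $a\in\ker P(v)\cap\ker P(e)$. By symmetry, $v\in\operatorname{im}P(e)$ and $P(a)e=0$. In particular $v,e,a$ are orthonormal. Put $b:=2P(v,a)e$, so that
\[P(v+ta)e=e+tb.\]
By (\ref{alg}), for all $t$,
\[|e+tb|^2=(1+t^2)\langle e+tb,e\rangle,\qquad\langle e+tb,v+ta\rangle=0.\]
Hence $v,e,a,b$ are orthonormal. The term of order $t$ in
\[P(v+ta)(e+tb)=(1+t^2)(e+tb)\]
shows that $P(v)b=0$.

If $c\in\ker P(v)$, then $P(c)v=0$, and (\ref{pol}) gives $P(v,c)c=0$. Polarizing in $c$ we find $P(v,b)a=-P(v,a)b$. Therefore
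\begin{equation}\label{two}
2\langle P(v,a)e,b\rangle=1,\qquad2\langle P(v,b)e,-a\rangle=1.
\end{equation}

Now transport $v,e,a,b$ in parallel along the geodesic tangent to $v$, and let $h(t):=2\langle P(v,a)e,b\rangle$. By (\ref{one}) and (\ref{two}), $h''(0)\leq0$. The last equation in (\ref{alg}) gives
\[2(\nabla_vP)(v,a)=-(\nabla_aP)(v),\qquad(\nabla^2_{a,v}P)(v)=0.\]
By the Ricci identity,
\[2(\nabla^2_{v,v}P)(v,a)=-(\nabla^2_{v,a}P)(v)=-[R(v,a),P(v)]+2P(v,R(v,a)v).\]
The linear form $c\mapsto2\langle P(v,c)e,b\rangle$ on $v^\perp$ has norm at most one and takes the value one at $a$. So it equals $\langle\cdot,a\rangle$. Using $P(v)e=e$ and $P(v)b=0$ we obtain
\[0\geq h''(0)=\ka(v,a)-R(v,a,e,b).\]
By (\ref{two}) the same argument applies with $(b,-a)$ in place of $(a,b)$, and gives
\[0\geq\ka(v,b)+R(v,b,e,a).\]
Adding the two inequalities and using the Bianchi identity,
\[\ka(v,a)+\ka(v,b)\leq R(v,e,a,b).\]
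With the normalization (\ref{norm}) the left side exceeds $2$. This contradicts (\ref{berger}).
\end{proof}

\subsection{An inequality for spinors}\label{spin} In this subsection $n=7$ or $8$ and we work in a single tangent space $\re^n$. Let $\Sp$ be an irreducible real Clifford module, of dimension $8$ or $16$ respectively \cite{LM}. Vectors act on $\Sp$ by skew maps, with $y^2=-|y|^2$. For orthonormal $a,b$, the element $a\wedge b\in\mathfrak{so}(n)$ acts as $\frac12ab$.

For a polynomial $u:\re^n\to\Sp\otimes\C$ and $\xi\in\mathfrak{so}(n)$ put
\[(L_\xi u)(y):=-du_y(\xi y),\qquad(\xi.u)(y):=\xi\,u(y)+(L_\xi u)(y).\]
Given an orthonormal basis $\{\xi_\alpha\}$ of $\Lambda^2\re^n$, define
\[\cP(u):=\Re\sum_\alpha\int_{S^{n-1}}\langle(\cR\xi_\alpha).u,L_{\xi_\alpha}u\rangle.\]
This is the curvature term of the Pestov identity for spinors.

\begin{Proposition}\label{ineq}
Suppose $1<\ka<4$. Let $u\neq0$ be a homogeneous harmonic polynomial of degree $k\geq1$ with values in $\Sp\otimes\C$, such that $z\,u(z)=0$ for all null $z$. Then $\cP(u)>0$.
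\end{Proposition}

\begin{proof} The hypothesis says that $y\,u(y)=|y|^2h(y)$, with $h$ harmonic of degree $k-1$. This holds for the real and imaginary parts separately, so we may assume that $u$ is real. Put
\[m:=n-1,\qquad N:=k+n-2,\qquad\beta:=2N-m-1.\]

Let $\{e_a\}$ be an orthonormal basis of $y^\perp=T_yS^m$. We write $\partial_a$ for covariant derivatives on the sphere, with $\Sp$ regarded as a trivial bundle, and we put $u_a=\partial_au$, $u_{ab}=\partial_a\partial_bu$. Repeated indices are summed until further notice. Consider the skew maps
\[\ga_a:=e_ay,\qquad\ga_{bc}:=\tfrac12[e_b,e_c]=-\ga_c\ga_b-\delta_{bc}.\]
They satisfy $\partial_a\ga_{bc}=\delta_{ab}\ga_c-\delta_{ac}\ga_b$.

Taking the Euclidean Laplacian of $y\,u=|y|^2h$ gives $e_au_a+k\,y\,u=(n+2k-2)\,y\,u$ on the sphere. Hence
\begin{equation}\label{dirac}
\ga_au_a=Nu,\qquad\ga_{bc}u_b=-N\ga_cu-u_c.
\end{equation}
Since $u$ is a spherical harmonic, we also have
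\begin{equation}\label{eigen}
\int_{S^m}\langle u_a,u_a\rangle=kN\int_{S^m}|u|^2.
\end{equation}

Define
\[\cK_{ac}:=\langle\cR(y\wedge e_a),y\wedge e_c\rangle,\qquad T_{abc}:=\langle\cR(y\wedge e_a),e_b\wedge e_c\rangle.\]
Evaluating the integrand of $\cP$ in the basis $\{y\wedge e_a,\ e_b\wedge e_c\}$ we find
\[\cP(u)=\int_{S^m}\big\{\cK_{ac}\langle u_c+\tfrac12\ga_cu,u_a\rangle-\tfrac14T_{abc}\langle\ga_{bc}u,u_a\rangle\big\}.\]

We now eliminate $T$. We have $\partial_b\cK_{ac}=T_{abc}+T_{cba}$, so the Bianchi identity gives $\partial_b\cK_{ac}-\partial_c\cK_{ab}=3T_{abc}$. Thus $\frac32T_{abc}\ga_{bc}=(\partial_b\cK_{ac})\ga_{bc}$, and integrating by parts,
\begin{multline*}
-\frac32\int_{S^m}T_{abc}\langle\ga_{bc}u,u_a\rangle\\
=\int_{S^m}\cK_{ac}\big\{(m-1)\langle\ga_cu,u_a\rangle+\langle\ga_{bc}u_b,u_a\rangle+\langle\ga_{bc}u,u_{ab}\rangle\big\}.
\end{multline*}
The middle term is given by (\ref{dirac}). For the last one, note that (\ref{dirac}) implies $\langle\ga_{bc}u,u_b\rangle=\langle u,u_c\rangle$. Differentiating this,
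\[\langle\ga_{bc}u,u_{ab}\rangle=\partial_a\langle u,u_c\rangle-(N+1)\langle\ga_cu,u_a\rangle-\langle u_a,u_c\rangle-N\delta_{ac}|u|^2.\]
Collecting terms and integrating by parts once more, we arrive at
\begin{multline}\label{six}
6\cP(u)=\int_{S^m}\Big\{\cK_{ac}\big(4\langle u_a,u_c\rangle+\beta\langle u,\ga_cu_a\rangle-N\delta_{ac}|u|^2\big)\\
-d_c\langle u,u_c\rangle\Big\},
\end{multline}
where $d_c:=\partial_a\cK_{ac}=T_{aac}$.

From here on all sums are written out. At a given $y$ choose the $e_a$ to be eigenvectors of $\cK$, with eigenvalues $\ka_a\in(1,4)$. Put $q(s):=(s-1)(4-s)$.

The operator $A=-R(\cdot,e_a)e_a$ on $e_a^\perp$ has spectrum in $(1,4)$, and $Ay=\ka_ay-\sum_cT_{aac}e_c$. So $\langle q(A)y,y\rangle\geq0$ gives $\sum_cT_{aac}^2\leq q(\ka_a)$. Each $d_c$ is a sum of at most $m-1\leq6$ non-zero terms, hence
\begin{equation}\label{div}
|d|^2\leq6\sum_aq(\ka_a).
\end{equation}

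For almost every $y$ we have $u(y)\neq0$, and we write
\[\ga_au_a=t_au+\eta_a,\qquad\eta_a\perp u.\]
Then $\sum_at_a=N$ and $|u_a|^2=t_a^2|u|^2+|\eta_a|^2$. Also $\langle u,u_a\rangle=\langle\ga_au,\eta_a\rangle$, so by (\ref{div}),
\[\sum_a\big(4|\eta_a|^2-d_a\langle u,u_a\rangle\big)\geq-\tfrac1{16}|d|^2|u|^2\geq-\tfrac38|u|^2\sum_aq(\ka_a).\]

Let $\mu\geq0$ and $\nu$ be constants. By (\ref{eigen}) we may add
\[\mu\Big(\sum_a|u_a|^2-kN|u|^2\Big)+\nu\Big(N-\sum_at_a\Big)|u|^2\]
to the integrand of (\ref{six}) without changing the integral. Minimizing over each $t_a$ we obtain
\[6\cP(u)\geq\int_{S^m}|u|^2\sum_a\big\{G(\ka_a)-\tfrac38q(\ka_a)\big\},\]
where
\[G(s):=\frac{N(\nu-\mu k)}{m}-Ns-\frac{(\beta s-\nu)^2}{4(4s+\mu)}.\]
For $k\geq2$ we choose $\mu,\nu$ so that $G>\frac38q$ on $(1,4)$.

If $k=2$, then $\beta=N=m+1\leq8$. Take $\mu=2$ and $\nu=4N$. Then
\[G(s)=N(4-s)\left(1-\frac{N(4-s)}{4(4s+2)}\right)\geq\frac{6N\,q(s)}{4s+2}\geq\frac N3q(s)>\frac38q(s).\]

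If $k\geq3$, then $N\geq8$. Take $\mu=0$ and $\nu=4N-6$. Since $m\leq7$,
\[G(1)\geq\frac{N(4N-6)}7-N-\frac{(N+1)^2}4,\]
\[G(4)\geq\frac{(k+6)(4k-10)}7-\frac{(2k-1)^2}{16}.\]
The right sides are increasing for $N\geq8$ and $k\geq3$, and their initial values are $41/28$ and $113/112$. As $G$ is concave, $G>1$ on $[1,4]$, whereas $\frac38q\leq27/32$.

Finally, if $k=1$, then $u=-y\,h$ with $h$ constant. Hence $t_a=1$ and $\eta_a=0$, and the integrand of (\ref{six}) is $3|u|^2\sum_a\ka_a>0$.
\end{proof}

To connect $\cP$ with (\ref{bochner}) we use a special case of Tuynman's formula for Toeplitz operators \cite{Tu}. Let $V_2$ be the manifold of orthonormal pairs in $\re^n$.

\begin{Lemma}\label{toeplitz}
There is $c=c(n,k)>0$ such that, for every homogeneous harmonic polynomial $u$ of degree $k$ with values in $\Sp\otimes\C$,
\[\Re\int_{V_2}\langle-i\,(R(v,w).u)(z),u(z)\rangle=c\,\cP(u).\]
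\end{Lemma}

\begin{proof} Fix $\xi\in\mathfrak{so}(n)$ and put $s:=\langle\xi,v\wedge w\rangle$. Then $\xi z=-isz+\zeta$ with $\zeta\in W$. Let $Y$ and $Y'$ be the vector fields $\dot z=\zeta$ and $\dot z=i\zeta$ on $V_2$.

The field $Y$ preserves volume, because $\dot z=\xi z$ and $\dot z=isz$ do. Complete $v,w$ to a frame, and let $V_j$ be the $2(n-2)$ invariant fields on $SO(n)$ which rotate $v$ or $w$ towards one of the other frame vectors. Then $Y'$ lifts to $\sum_j(V_js)V_j$, so its divergence is $\sum_jV_j^2s=-2(n-2)s$.

Let $p,p'$ be scalar homogeneous polynomials of degree $k$, evaluated at $z$. Then
\[(L_\xi p)\,\bar p'=iks\,p\bar p'-\tfrac12(Y-iY')(p\bar p'),\]
and therefore
\[\int_{V_2}(L_\xi p)\,\bar p'=i(k+n-2)\int_{V_2}s\,p\bar p'.\]
Write $R(v,w)=\sum_\alpha s_\alpha\cR\xi_\alpha$ with $s_\alpha=\langle\xi_\alpha,v\wedge w\rangle$. The integral in the lemma becomes
\[\sum_\alpha\int_{V_2}\langle(\cR\xi_\alpha).u,is_\alpha u\rangle=\frac1{k+n-2}\sum_\alpha\int_{V_2}\langle(\cR\xi_\alpha).u,L_{\xi_\alpha}u\rangle.\]
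By Schur's lemma, the $L^2$ products over $V_2$ and over $S^{n-1}$ are proportional on harmonic polynomials of degree $k$.
\end{proof}

\section{Proof of Theorem B}

Suppose the frame flow is not ergodic. After passing to a finite cover, the group $H$ of Theorem \ref{brin} is connected and different from $SO(n-1)$.

\subsection{The reducible case} Suppose $H$ acts reducibly on $\re^{n-1}$. Then $\cN$ has an invariant symmetric endomorphism which is not scalar. Its even and odd parts are invariant too, and invariant endomorphisms have constant eigenvalues.

By Proposition \ref{proj}, applied to spectral projections, every even invariant symmetric endomorphism is scalar. So there is an odd one $A\neq0$, and after scaling $A^2=1$. The trace of $A$ is constant and odd, hence zero. Therefore $n-1$ is even and $TS^{n-1}$ splits into two subbundles of rank $(n-1)/2$. This is impossible, since it forces the Euler class of $TS^{n-1}$ to vanish.

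\subsection{The irreducible case} By Theorem \ref{top} and Lemma \ref{e7} we now have $n=7$ or $8$. The group $SO(n)$ acts on $\operatorname{End}\Sp\cong\Sp\otimes\Sp$. Let $E\to M$ be the complexified associated bundle; it is defined whether or not $M$ is spin. We first construct an even invariant section $\Theta$ of $\pi^*E$.

If $n=7$, then $\cN$ has an invariant orthogonal complex structure. It is unique up to sign, because the commutant of $H$ is a division algebra and $\re^6$ is not quaternionic. Let $\omega$ be its $2$-form. Clifford multiplication by $\omega$ has eigenvalues $\pm3i$, each simple, and $\pm i$. Put $\Theta:=-(\omega^2+1)/8$.

If $n=8$, then $\cN$ has an invariant $G_2$-form $\varphi$ inducing its metric. The spin representation of $Spin(7)$ restricts to $G_2$ as $\re\oplus\re^7$, so $H$ preserves just one line in it. Thus $H$ lies in just one conjugate of $G_2$, and $\varphi$ is unique up to sign. The square of Clifford multiplication by $\varphi$ on $\Sp$ has eigenvalues $49$, with multiplicity two, and $1$. Put $\Theta:=(\varphi^2-1)/48$.

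In both cases $\Theta(x,y)$ is a real orthogonal projection of rank two which commutes with $y$. It is invariant, and by the uniqueness statements it is even. Hence
\[\Pi:=\tfrac12(1-iy)\Theta\]
is an invariant field of Hermitian projections of rank one, with
\begin{equation}\label{pi}
y\,\Pi(y)=i\,\Pi(y),\qquad\Pi(-y)=\Pi(y)^T.
\end{equation}
By Theorem \ref{finite}, $\Pi$ has finite degree $\ell$. Let $U$ be its leading term.

\begin{Lemma}\label{root}
If $U_x\neq0$, then $\ell=2k$ with $k\geq1$, and there is a homogeneous harmonic polynomial $u$ of degree $k$ with values in $\Sp\otimes\C$ such that
\[U_x(z)=u(z)\otimes u(z),\qquad z\,u(z)=0\]
for all null $z\in T_xM\otimes\C$.
\end{Lemma}

\begin{proof} The divisor class group of a smooth projective quadric of dimension at least three is generated by a hyperplane section \cite[Exercise II.6.5]{Ha}. So $\cO:=\C[y]/(|y|^2-1)$ is a unique factorization domain. Since the null cone is irreducible, leading terms in $\cO$ multiply on it. In particular, the units of $\cO$ are the non-zero constants.

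The matrix $\Pi(x,\cdot)$ has entries in $\cO$, rank one and trace one. Therefore $\Pi=\sigma\tau^T$, where $\sigma,\tau$ are column vectors over $\cO$ with $\tau^T\sigma=1$. By (\ref{pi}),
\[\tau(y)\sigma(y)^T=\sigma(-y)\tau(-y)^T.\]
Applying both sides to $\tau(y)$ gives $\tau(y)=c(y)\sigma(-y)$ with $c\in\cO$. Since $\tau^T\sigma=1$, the element $c$ is a unit. Thus
\[\Pi(y)=c\,\sigma(y)\otimes\sigma(-y)\]
with $c$ constant. Let $k=\deg\sigma$ and take for $u$ a suitable multiple of the leading term of $\sigma$. By (\ref{pi}) we have $y\sigma=i\sigma$, hence $z\,u(z)=0$ for all null $z$. Null vectors span $\C^n$, so $u$ is not constant.
\end{proof}

We do not need to choose $u$ smoothly in $x$, because we can work with the $L^1$ norm of $\hat U$. For $\varepsilon>0$ put $F_\varepsilon:=(|\hat U|^2+\varepsilon^2)^{1/2}$. Since $|X_jF_\varepsilon|\leq|X_j\hat U|$, we have
\[F_\varepsilon\,\cL F_\varepsilon\geq\Re\langle\cL\hat U,\hat U\rangle.\]
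Divide by $F_\varepsilon$, integrate over $V_2M$ and let $\varepsilon\to0$. By dominated convergence,
\begin{equation}\label{kato}
\int_{\{\hat U\neq0\}}\frac{\Re\langle\cL\hat U,\hat U\rangle}{|\hat U|}\leq0.
\end{equation}

The right side of (\ref{bochner}) involves only the restriction of $U_x$ to the null cone, and it obeys the Leibniz rule. So over a point with $U_x\neq0$, the integrand in (\ref{kato}) equals
\[2\Re\langle-i\,(R(v,w).u)(z),u(z)\rangle,\]
with $u$ as in Lemma \ref{root}. By Lemma \ref{toeplitz} and Proposition \ref{ineq}, its integral over the fibre is positive. The points with $U_x\neq0$ form a non-empty open set, and the other fibres do not contribute. This contradicts (\ref{kato}).\qed

\section{Proof of Theorem C}

If a finite cover of $M$ is K\"ahler, the holonomy group of $M$ lies in a finite extension of a subgroup of $U(n/2)$. The frame flow preserves the holonomy subbundles, so it is not ergodic.

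Conversely, suppose the frame flow is not ergodic and pass to a finite cover for which $H$ is connected. By Theorem \ref{top} and Lemma \ref{e7}, $H$ preserves a subspace of dimension $r$ with $0<2r\leq n-1$. Then $S^{n-1}$ carries $r$ independent vector fields \cite[Theorem 27.16]{St}. For $n\equiv2\pmod4$ this forces $r=1$ \cite{Ad}, and for $n=4$ we have $r=1$ anyway. Since $H$ is connected, $\cN$ has an invariant unit section $u$.

The even part of $u$ has constant length. If it were non-zero, it would give an even self-map of $S^{n-1}$ orthogonal to the identity, and hence homotopic to it. Even maps have even degree, so $u$ is odd.

By Proposition \ref{degree}, $\deg u<3$. Thus $u(x,y)=J_xy$, where $J$ is an orthogonal almost complex structure. The equation $\X u=0$ reads $(\nabla_yJ)y=0$, so $J$ is nearly K\"ahler. We conclude as in \cite{CLMS}. By a theorem of P.-A. Nagy \cite{Na}, the universal cover is the product of a K\"ahler manifold and a strict nearly K\"ahler manifold, and the latter has positive Ricci curvature. Since $K<0$, the second factor is absent and $J$ is parallel.\qed

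\section{Appendix}

Here we exclude the last case of Theorem \ref{top}. The argument is elementary and may be known to topologists.

\begin{Lemma}\label{e7}
The structure group of $TS^{133}$ does not reduce to the adjoint group $G\subset SO(133)$ of $E_7$.
\end{Lemma}

\begin{proof} Suppose the clutching map of $TS^{133}$ can be taken to be $c:S^{132}\to G$. Choose orthonormal vectors $a,b$ in a Cartan subalgebra of $\mathfrak e_7=\re^{133}$. Let $\psi(h):=(ha,hb)$ be the orbit map from $G$ to the Stiefel manifold $V_2(\re^{133})$.

The map $\psi$ factors through the quotient of $G$ by a maximal torus, which has dimension $126$. The Stiefel manifold is $130$-connected. Hence $\psi$ is null-homotopic, and so is $\psi\circ c$. This means that $S^{133}$ has two independent vector fields, which is false because $134\equiv2\pmod4$ \cite{Ad}.
\end{proof}

\end{document}
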